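# The degenerate set in the high activation energy limit has codimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify, in every dimension, the equation satisfied by limits of the flame propagation model $\Delta u_\varepsilon-\partial_tu_\varepsilon=\beta_\varepsilon(u_\varepsilon)$: the degenerate defect measure in Weiss's 2003 theorem vanishes. The whole free boundary has locally finite parabolic Hausdorff measure of codimension one, and its degenerate part has codimension at least two. The last bound is sharp. It is new even for time-independent solutions, where it answers a question of Kriventsov and Weiss.

## 1. Introduction

Let $n\ge2$, let $\Omega\subset\mathbb R^n$ be open and connected, and put $\Omega_T=\Omega\times(0,T)$. Consider nonnegative solutions of
$$\Delta u_\varepsilon-\partial_tu_\varepsilon=\beta_\varepsilon(u_\varepsilon):=\varepsilon^{-1}\beta(u_\varepsilon/\varepsilon),\tag{1.1}$$
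where $\beta$ is Lipschitz, positive on $(0,1)$, zero elsewhere, and $\int\beta=\frac12$. Formally, a limit $u$ as $\varepsilon\to0$ is caloric in $\{u>0\}$ and satisfies $|\nabla u|=1$ on the free boundary. The problem of finding the equation that a general limit actually satisfies goes back to Caffarelli and Vázquez [CV].

### Previous results

Uniform estimates, and the free boundary condition under additional hypotheses, were obtained in [CV, CLW]. For general limits of the Cauchy problem, Weiss [W1] proved that at almost every time $\Delta u-u_t$ is the sum of three terms:

- surface measure on a regular part of the free boundary;
- a rectifiable measure on the points where $u$ looks like $\theta|x\cdot\nu|$;
- an unidentified measure $\lambda$ on the *degenerate* points, where $u$ vanishes faster than linearly.

Degenerate points do occur [WZ]. Regularity near flat points is proved in [AW]. In two dimensions $\lambda$ can be treated through planar harmonic measure; see the account in [KW].

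Kriventsov and Weiss [KW] settled the **time-independent** case in all dimensions: $\lambda=0$, and the free boundary is rectifiable with locally finite $\mathcal H^{n-1}$ measure. They suggest that the degenerate set should have codimension two and leave this open [KW, §3.1]. Restrepo [R] has weakened their Lipschitz hypothesis. Recent work on the time-dependent problem concerns singularity formation [LMZ] and long-time limits [AFS]. To my knowledge, both the time-dependent problem and the codimension-two question have remained open.

### Results

Write $X=(x,t)$ and $d(X,X')=\max(|x-x'|,|t-t'|^{1/2})$. Balls, Hausdorff measures and dimension for $d$ are denoted by $Q_r(X)$, $\mathcal P^k$ and $\dim_{\mathcal P}$. Space-time has dimension $n+2$. The time slice of a set $E$ is $E^t$.

**Definition.** A *variational solution* is a pair $(u,\chi)$ with the following properties. The function $u\ge0$ is locally $d$-Lipschitz, $u_t\in L^2_{\rm loc}$, and $\chi$ is measurable with values in $\{0,1\}$. In $\{u>0\}$ we have $u_t=\Delta u$ and $\chi=1$ a.e. Finally, with $\ell=|\nabla u|^2+\chi-1$, in distributions,
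$$\operatorname{div}(2\nabla u\otimes\nabla u-\ell I)=2u_t\nabla u,\tag{V1}$$
$$\partial_t\ell\le2\operatorname{div}(u_t\nabla u)-2u_t^2.\tag{V2}$$

The variational solutions of [KW] are time-independent examples.

Let $\Gamma=\Omega_T\cap\partial\{u>0\}$ and $u_{X,r}(y,\tau)=r^{-1}u(x+ry,t+r^2\tau)$. A *blow-up* at $X$ is a locally uniform limit of $u_{X,r_k}$ on $\{\tau\le0\}$, with $r_k\to0$. We split $\Gamma$ into three sets, where $\nu$ denotes a unit vector:

- $R$: the points at which some blow-up is $(y\cdot\nu)_+$;
- $\Sigma_*$: the points at which the blow-up is unique and equals $\theta(X)|y\cdot\nu|$ with $\theta(X)>0$;
- $S=\Gamma\setminus(R\cup\Sigma_*)$, which contains all degenerate points.

**Theorem 1.** *Let $(u,\chi)$ be a variational solution in $\Omega_T$. Assume one of the following:*

*(H1) $u(\cdot,t)\not\equiv0$ for every $t$;*

*(H2) $\Omega=\mathbb R^n$, $u\not\equiv0$, and $u,\nabla u$ are bounded on $\mathbb R^n\times J$ for each compact $J\subset(0,T)$.*

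*Then:*

*(a) $\chi=1_{\{u>0\}}$ a.e.*

*(b) $\Gamma$ has locally finite $\mathcal P^{n+1}$ measure.*

*(c) $\dim_{\mathcal P}S\le n$.*

*(d) For a.e. $t$, the set $\Gamma^t$ is countably $\mathcal H^{n-1}$-rectifiable with locally finite measure, $\dim_{\mathcal H}S^t\le n-2$, and*
$$\Delta u-u_t=\mathcal H^{n-1}\llcorner\partial^*\{u(\cdot,t)>0\}+2\theta\,\mathcal H^{n-1}\llcorner\Sigma_*^t .\tag{1.2}$$

Here $\partial^*$ is the reduced boundary. Equation (1.2) needs neither (H1) nor (H2). Indeed, (H1) holds on each component of the open set $\{t:u(\cdot,t)\not\equiv0\}$, and both sides vanish at almost every other time.

**Corollary 2.** *(i) A uniformly bounded sequence of nonnegative solutions of (1.1), with $\varepsilon\to0$, has a subsequence converging locally uniformly to a variational solution. The limit satisfies (1.2) for a.e. $t$. If $\Omega=\mathbb R^n$ and $u\not\equiv0$, all of Theorem 1 applies.*

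*(ii) For a time-independent variational solution, $S$ has Hausdorff dimension at most $n-2$ as a subset of $\Omega$.*

Part (ii) is immediate from (d). Part (i) follows from Theorem 1, Lemma 3 below, and the interior estimate of [CV, CLW]: solutions $0\le u_\varepsilon\le C$ are locally $d$-Lipschitz, with a constant depending only on $n,\beta,C$ and the distance to the boundary.

The example $u=|x_1x_2|$, $\chi=1$ shows that the dimension bounds are sharp. The last term in (1.2) cannot be omitted [W1, KW].

### Method

The starting point is the idea of Varvaruca and Weiss [VW1, VW2], also present in the announcement [W2] and in [KW]. At points of highest density, the excess of the monotonicity formula divided by the $L^2$ height is a monotone frequency. We use it with Poon's Gaussian weight [P].

The main new step is Lemma 9. On a set that spreads in more than $n$ parabolic dimensions, the frequency excess must drop by a fixed *fraction*, however small that excess is. This gives power decay outside a set of codimension almost two. We need neither compactness of frequency blow-ups nor a Reifenberg theorem.

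Lemma 5 and the alternative "decay or concentration near a smaller set" are in the spirit of Simon [S]. Subtracting homogeneity relations at several centres is familiar from [DMSV], and counting by sequences of scales from [CN]. Lemma 6 is a nonlinear counterpart of space-like unique continuation [EFV].

## 2. Compactness

A continuous $u\ge0$ that is caloric where positive is subcaloric. So $\mu=\Delta u-u_t$ is a nonnegative Radon measure supported in $\Gamma$, and $u\mu=0$. Mollification gives
$$(\Delta-\partial_t)u^2=2|\nabla u|^2,\qquad|\nabla\chi|\le2L\mu,\tag{2.1}$$
where $L$ is a local bound for $|\nabla u|$. For the second statement, write (V1) as
$$\nabla\chi=\operatorname{div}(2\nabla u\otimes\nabla u-|\nabla u|^2I)-2u_t\nabla u .$$
With a smooth $f$ in place of $u$, the right side equals $2(\Delta f-f_t)\nabla f$.

For solutions of (1.1) put $\chi_\varepsilon=2\int_0^{u_\varepsilon/\varepsilon}\beta$. Then (V1), (V2) and the second statement of (2.1) hold by direct computation. The next lemma is essentially in [W1].

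**Lemma 3.** *Let $(u_k,\chi_k)$ be variational solutions, or pairs $(u_{\varepsilon_k},\chi_{\varepsilon_k})$ with $\varepsilon_k\to0$. Suppose $u_k$ is locally bounded in the $d$-Lipschitz norm. Along a subsequence, $u_k\to u$ locally uniformly, $\nabla u_k\to\nabla u$ and $\chi_k\to\chi$ in $L^2_{\rm loc}$, and $\partial_tu_k\rightharpoonup u_t$ in $L^2_{\rm loc}$. The limit is a variational solution.*

*Proof.* Testing (V2) with the square of a cutoff bounds $\partial_tu_k$ in $L^2_{\rm loc}$. The measures $\mu_k$ are locally bounded. Take a locally uniform limit $u$, which is caloric where positive, and a weak-* limit $\chi$. Since $u_k\mu_k$ is zero or at most $\varepsilon_k\mu_k$,
$$2|\nabla u_k|^2=(\Delta-\partial_t)u_k^2-2u_k\mu_k\rightharpoonup(\Delta-\partial_t)u^2=2|\nabla u|^2.$$
Hence the gradients converge strongly.

For $0\le\varphi\in C_c^\infty(\Omega)$, the functions $t\mapsto\int\varphi\ell_k\,dx$ are locally bounded. By (V2) their derivatives have upper bounds that are bounded in $L^2_{\rm loc}$, so the functions are bounded in $BV_{\rm loc}$. It follows that $\int\varphi\chi_k\,dx\to\int\varphi\chi\,dx$ in $L^1_{\rm loc}(dt)$. Thus spatial mollifications of $\chi_k$ converge strongly. As $|\nabla\chi_k|\le2L\mu_k$, so do the $\chi_k$.

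In the case of (1.1), the set $\{\delta<u_k/\varepsilon_k<1-\delta\}$ has locally measure at most $C_\delta\varepsilon_k$, because $\mu_k$ is bounded. So $\chi\in\{0,1\}$ a.e. Finally, (V1) passes to the limit, and so does (V2), by lower semicontinuity. ∎

## 3. The monotonicity formula and an upper bound for it

Fix an open set $U\Subset\Omega_T$. Take $\zeta\in C_c^\infty(\Omega;[0,1])$ equal to $1$ near the spatial projection of $\overline U$. Put $w=\zeta u$, $m=\zeta^2(1-\chi)$ and $\tilde\ell=\zeta^2\ell$, extended by zero. All centres $X$ lie in $U$, all radii are small, and constants are uniform in both.

Let $G_X$ be the backward heat kernel with pole $X$. Let $\gamma$ be the standard Gaussian measure on $\mathbb R^n$, and let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\gamma)$. We always write $r=e^s$, and a dot means $\partial_s$. Set
$$v(y,s)=v_X(y,s)=r^{-1}w(x+ry,\,t-r^2/2).$$
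In integrals against $\gamma$, the functions $m,\tilde\ell,w_t$ are also evaluated at $(x+ry,t-r^2/2)$. This substitution turns $G_X\,dx'$ into $d\gamma(y)$. Define
$$p=v+\dot v=y\cdot\nabla v-rw_t,\qquad H(X,r)=\|v\|^2,\qquad M(X,r)=\int m\,d\gamma.$$

The cutoff produces harmless errors. The first identity in (2.1) holds for $w$ up to a bounded term supported in $\operatorname{spt}\nabla\zeta$. Relations (V1) and (V2) hold for $(w,\tilde\ell)$ up to terms $f+\operatorname{div}g$, with $f,g\in L^1$ supported in the same set. On that set $G_X$ and its derivatives, multiplied by any fixed power of $1/r$, are $O(\omega)$. Here
$$\omega=\omega(r)=e^{-c_0/r^2}$$
for a fixed $c_0>0$.

**Lemma 4** (Weiss's formula [W1], localized). *There is a nondecreasing function $W(X,\cdot)$ such that, for a.e. $r$,*
$$W=\|\nabla v\|^2-H-M+O(\omega),\tag{3.1}$$
$$\tfrac12\dot H=\langle v,\dot v\rangle=\|\nabla v\|^2-H+O(\omega)=W+M+O(\omega),\tag{3.2}$$
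*and, as measures in $s$,*
$$\dot W\ge2\|\dot v\|^2.\tag{3.3}$$

*Proof.* Use variables $(x',t')$ with $t'=t-r^2/2$, so that $d/ds=-r^2\,d/dt'$. Put $G=G_X$ and $b=(x'-x)/r^2$. Then $\nabla G=-bG$ and $D^2G=(b\otimes b-r^{-2}I)G$.

Testing (2.1) with $G$ gives the middle equality in (3.2). Test (V2) with $G$ and (V1) with $\nabla G$. Up to cutoff errors,
$$\begin{aligned}\frac d{dt'}\int\tilde\ell G&\le-\int\tilde\ell\,\Delta G-2\int w_t\nabla w\cdot\nabla G-2\int w_t^2G\\&=-2\int(b\cdot\nabla w-w_t)^2G+\frac2{r^2}\int|\nabla w|^2G.\end{aligned}$$
Thus, again up to errors,
$$\frac d{ds}\int\tilde\ell\,d\gamma\ge2\|p\|^2-2\|\nabla v\|^2=2\|\dot v\|^2+\dot H.$$
The error is bounded by a function $f_X\ge0$ with $\int_{-\infty}^sf_X=O(\omega)$. Let $W$ be the right-continuous representative of $\int\tilde\ell\,d\gamma-H+\int_{-\infty}^sf_X$. ∎

Put $\Theta(X)=W(X,0+)$, which does not depend on $\zeta$. The average
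$$\overline W(X,r)=\int_s^{s+1}\big(\|\nabla v\|^2-H-M\big)\,ds'$$
is continuous in $X$ and tends to $\Theta(X)$ as $r\to0$. Also $\Theta\le W\le\overline W+O(\omega(3r))$. So $\Theta$ is upper semicontinuous.

If $u(X)>0$, then $\Theta(X)=-\infty$. If $u(X)=0$, then $H\le C$, so $\Theta(X)$ is finite and $\int_{-\infty}\|\dot v\|^2ds<\infty$. In that case every blow-up is parabolically homogeneous of degree one, and (3.2) gives
$$\int_s^{s+1}|M+\Theta(X)|\,ds'\to0\qquad(s\to-\infty).\tag{3.4}$$
In particular $-1\le\Theta(X)\le0$. The *set of highest density*
$$\Sigma=\{X\in\Omega_T:\Theta(X)=0\}$$
is therefore relatively closed.

Fix $0\le\psi\in C_c^\infty(-4,-3)$ with $\int\psi=1$, and put $\Psi(y,\tau)=\psi(\tau)G_0(y,\tau)$. Given a unit vector $\nu$, let $\nabla'$ be the gradient along $\nu^\perp$. Define
$$\mathcal D(X,r)=\min_{|\nu|=1}\iint\Big(|\partial_\tau w_{X,r}|^2+(1+|y|^2)|\nabla'w_{X,r}|^2\Big)\Psi,\qquad\mathcal E(X,r)=\iint|\nabla w_{X,r}|^2\Psi.$$
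The quantity $\mathcal D$ measures the failure to be static and one-dimensional.

**Lemma 5.** $W(X,r)\le C\mathcal D(X,r)+C\omega(4r)$.

*Proof.* Fix $\nu$, and write $z=y\cdot\nu$ and $v_z=\partial_\nu v$. We first omit the cutoff errors. Testing (V1) with $((x'-x)\cdot\nu)\,\nu\,G_X$ gives, for a.e. radius,
$$\int\big(\tilde\ell(1-z^2)-2v_z^2+2zv_zp\big)\,d\gamma=0.$$
In the term $z^2\tilde\ell$ substitute $\tilde\ell=v_z^2+|\nabla'v|^2-m$. By (3.2), $\|v_z\|^2=\langle v,p\rangle-\|\nabla'v\|^2$. Hence
$$W=\int\big(z^2v_z^2-2zv_zp+2vp-v^2+(z^2-2)|\nabla'v|^2-z^2m\big)\,d\gamma.$$
The first four terms add up to $(zv_z-p)^2-\dot v^2$, and $zv_z-p=rw_t-y\cdot\nabla'v$. We obtain the identity
$$W+\|\dot v\|^2+\int\big(z^2m+2|\nabla'v|^2\big)d\gamma=\int\big((rw_t-y\cdot\nabla'v)^2+z^2|\nabla'v|^2\big)d\gamma.$$
Since $m\ge0$, it follows that $W\le2\int(r^2w_t^2+|y|^2|\nabla'v|^2)\,d\gamma$.

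Apply this at the radii $r\sqrt{-2\tau}\in(r,4r)$, integrate against $\psi(\tau)\,d\tau$, and use the monotonicity of $W$. The integrated cutoff errors are $O(\omega(4r))$. ∎

## 4. The frequency on the set of highest density

Let $X\in\Sigma$, so that $W\ge0$. Where $H>0$ define
$$F=W/H,\qquad\Phi=e^rF+r.$$
The frequency is $1+F$, and $\Phi$ is a correction of $F$ that absorbs errors. By Lemma 4,
$$\dot F\ge\frac{2\|\dot v\|^2-2F\langle v,\dot v\rangle}H=\frac{2\|\dot v-Fv\|^2}H+\frac{2F\,(M+O(\omega))}H.$$
The volume term $M$ has the favourable sign. On any interval of small radii on which $H\ge\sqrt\omega$, we therefore have
$$\dot\Phi\ge r+\frac{2\|\dot v-Fv\|^2}H,\tag{4.1}$$
$$2F-r\le\frac{\dot H}H\le2F+\frac{2\|\dot v-Fv\|}{\sqrt H}\le2\Phi+1+\dot\Phi.\tag{4.2}$$

From now on we assume (H1) or (H2).

**Lemma 6.** *Each point of $\Sigma\cap U$ has a compact neighbourhood $K$ in $\Sigma$, and a constant $\Lambda$, such that*
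$$H(X,r)\ge r^\Lambda,\qquad\Phi(X,r)\le\Lambda$$
*for all $X\in K$ and all $r$ below a fixed radius.*

*Proof.* Say that $X\in\Sigma$ has *infinite order* if $H(X,r)\le e^{-c/r^2}$ for some $c>0$ and all small $r$. This does not depend on $\zeta$.

*Step 1: the lemma holds at points not of infinite order.* Put $\kappa=c_0/20$. At such a point there is an arbitrarily small $\bar r$ with
$$H(X,\bar r)>e^{-b},\qquad b=\kappa/\bar r^2.$$
This inequality persists for nearby $X\in\Sigma$, and it is all that we use.

By (3.2), $\dot H\ge-C\omega$. So $H\ge e^{-b}/2\ge\sqrt\omega$ on $[\bar r,e\bar r]$. Integrate the first inequality of (4.2) over this interval. Since $H\le C$, $\Phi$ is monotone and $b$ is large, we get $\Phi(X,\bar r)\le b$.

Now decrease $r$ from $\bar r$. As long as $H\ge\sqrt\omega$, we have $\Phi\le b$ and, by (4.2),
$$\log H(X,r)\ge-2b-(2b+1)\log(\bar r/r)\ge-2\kappa/r^2>\log\sqrt{\omega(r)}.$$
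By continuity these inequalities hold for all $r\le\bar r$. This proves the claim. It also shows that the points of infinite order form a relatively closed set.

*Step 2: under (H1) no point has infinite order.* Suppose $X=(x,t)$ does. By (3.2), $\int_{-\infty}^sM\le H/2+O(\omega)$, so this integral is also at most $e^{-c/r^2}$ for some $c>0$.

For $Y=(x',t)$, the ratio $G_Y/G_X$ at time $t-r^2/2$ has $L^2(G_X)$ norm $e^{|x-x'|^2/2r^2}$. Since $w$ and $m$ are bounded, Cauchy–Schwarz gives
$$H(Y,r)\le Cr^{-1}H(X,r)^{1/2}e^{|x-x'|^2/2r^2},\qquad M(Y,r)\le M(X,r)^{1/2}e^{|x-x'|^2/2r^2}.$$
So for $x'$ near $x$ we have $u(Y)=0$, then $\Theta(Y)=0$ by (3.4), and $Y$ has infinite order. The points of infinite order are thus open and closed in $\Omega\times\{t\}$. Hence $u(\cdot,t)\equiv0$, a contradiction.

*Step 3: under (H2) no point has infinite order.* By (V2), $u_t$ is bounded in $L^2(B_1(x')\times J)$ uniformly in $x'$. We may therefore take $\zeta\equiv1$. Then Lemma 4 holds without errors for all $r<\sqrt{2t}$, and (4.1) and (4.2) hold wherever $H>0$.

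As $u\not\equiv0$ is subcaloric, the maximum principle gives $u(\cdot,t')\not\equiv0$ for all small $t'$. So $H(X,\bar r)>0$ for some $\bar r$. Integrating (4.2) downwards gives $H(X,r)\ge cr^C$. ∎

Fix such a set $K$. Constants may now depend on $K$. By (4.2), for $X\in K$, $\lambda\ge1$ and $\lambda r$ small,
$$C^{-1}H(X,r)\le H(X,\lambda r)\le C\lambda^CH(X,r).\tag{4.3}$$
Moreover, any error $O(e^{-c/r^2})$ is at most $rH(X,r)$ for small $r$.

**Lemma 7.** *For $X\in K$ and small $r$:*

*(i) $w_{X,r}(y,\tau)\le CH(X,r)^{1/2}e^{|y|^2/100}$ for $|\tau|\le25$;*

*(ii) $H(Y,r)\le CH(X,r)$ if $d(X,Y)\le2r$;*

*(iii) $C^{-1}r^{n+1}H(X,r)^{1/2}\le\mu(Q_r(X))\le Cr^{n+1}H(X,r)^{1/2}$.*

*Proof.* (i) If $|ry|\ge\frac12\operatorname{dist}(x,\operatorname{spt}\nabla\zeta)$, use $w\le C$ and $H\ge r^\Lambda$. Otherwise use $(\partial_t-\Delta)w\le C1_{\operatorname{spt}\nabla\zeta}$ and Duhamel's formula from the rescaled time $-50$. With all integrals taken at that time,
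$$w_{X,r}(y,\tau)\le\Big(\int w_{X,r}^2G_0\Big)^{1/2}\Big(\int G_{(y,\tau)}^2/G_0\Big)^{1/2}+O(e^{-c/r^2}).$$
The first integral is $100H(X,10r)$. The second is a Gaussian integral, bounded by $Ce^{|y|^2/(100-2\tau)}\le Ce^{|y|^2/50}$. Now use (4.3).

Part (ii) follows by integrating (i). The upper bound in (iii) follows from (i) by testing $\mu$ with a cutoff.

Suppose the lower bound fails along $X_k\in K$ and $r_k\to0$. By (i), a subsequence of $f_k=w_{X_k,r_k}/H(X_k,r_k)^{1/2}$ converges locally weakly-* to a function $0\le f\le Ce^{|y|^2/100}$. This limit is caloric in $Q_1$.

Part (i) also gives $\|v\|_{L^4(\gamma)}\le C\|v\|$ at every small radius. By Hölder's inequality, $\int v\,d\gamma\ge c\|v\|$. With (4.3) this yields
$$c\lambda^C\le\int f_k(\lambda y,-\lambda^2/2)\,d\gamma(y)\le C\lambda\qquad(0<\lambda<1).$$
The same bounds hold for $f$ and a.e. $\lambda$. The upper bound forces $f(0)=0$. By the strong maximum principle, $f=0$ in $B_1\times(-1,0)$. The integral for $f$ is then $O(e^{-c/\lambda^2})$, contradicting the lower bound. ∎

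## 5. Homogeneity about many centres

Let $0<\rho\le\frac14$. A subset of a ball $Q_r$ is *$\rho$-thin* if it can be covered by $C_0\rho^{-n}$ balls of radius $\rho r$. We choose $C_0=C_0(n)$ so large that:

- $Q_1$ can be covered by $C_0\rho^{-n-2}$ balls of radius $\rho$;
- within $Q_1$, the union of two time slabs of thickness $2\rho^2$ and the Euclidean $\rho^2$-neighbourhood of an affine subspace of $\mathbb R^{n+1}$ of dimension at most $n-1$ is $\rho$-thin.

For the second property, note that an $(n-1)$-dimensional subspace contains $n-2$ orthonormal purely spatial directions. Use a net with spacing $\rho$ in those directions and $\rho^2$ in the remaining one.

**Lemma 8.** *Let $E\subset U$ lie in a ball $Q_r$ and not be $\rho$-thin. Let $0\le a\le\Lambda$ and $h,\sigma>0$. Suppose that, for all $Y\in E$,*
$$\sup_{[r,4r]}H(Y,\cdot)\le h^2,\qquad\int_{\log r}^{\log4r}\|\dot v_Y-av_Y\|^2\,ds\le\sigma^2h^2.$$
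*Then there are $X\in E$ and $|\alpha|\le\rho^{-2}$ such that*
$$\mathcal D(X,r)\le C\sigma^2h^2+2\alpha^2\mathcal E(X,r),\qquad|\alpha|\,\mathcal E(X,r)\le C\sigma h^2+C\omega(4r).\tag{5.1}$$
*The constant $C$ depends on $\rho$ and $\Lambda$, but not on $E,r,a,h,\sigma$.*

*Proof.* Choose $X\in E$ whose time is less than $\rho^2r^2$ above the infimum of the times in $E$. Rescale so that $X=0$ and $r=1$, and put $f=w_{X,r}$.

Since $E$ is not thin, we can successively choose $Y_k=(y_k,\tau_k)\in E$, for $0\le k\le n$, such that:

- $\rho^2\le\tau_k<2$ for all $k$;
- $|\tau_1-\tau_0|\ge\rho^2$;
- for $k\geq1$, $Y_k$ has Euclidean distance at least $\rho^2$ from the affine span of $Y_0,\dots,Y_{k-1}$.

All integrals below are over $\mathbb R^n\times(-4,-3)$. Put $g=\min_kG_{Y_k}$. Since $\tau_k\ge\rho^2$, each $G_{Y_k}$ is a strictly wider Gaussian than $G_0$. Hence any fixed polynomial times any fixed derivative of $\Psi$ is bounded by $Cg$.

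Let $Z_k=(y-y_k)\cdot\nabla+2(\tau-\tau_k)\partial_\tau$ and $N=1+a$. The radius $\lambda=\sqrt{2(\tau_k-\tau)}$ lies in $(1,4)$. At corresponding points, $(Z_k-N)f=\lambda(\dot v_{Y_k}-av_{Y_k})$. The hypotheses therefore give
$$\iint f^2g\le Ch^2,\qquad\iint|Z_kf-Nf|^2g\le C\sigma^2h^2.$$

The differences $Z_0-Z_k=(y_k-y_0)\cdot\nabla+2(\tau_k-\tau_0)\partial_\tau$ are $n$ constant vector fields. They are bounded, and their Gram determinant is at least $c(\rho)>0$. Their span is not purely spatial. So, after a spatial rotation, it has the basis
$$\partial_1,\dots,\partial_{n-1},\qquad A=\partial_\tau+\alpha\partial_n,\qquad\text{where }\alpha=\frac{(y_1-y_0)\cdot e_n}{2(\tau_1-\tau_0)}.$$
We have $|\alpha|\le\rho^{-2}$, and each basis field is a combination of the $Z_0-Z_k$ with bounded coefficients. Thus, with $\nu=e_n$,
$$\iint\big(|\nabla'f|^2+|Af|^2\big)g\le C\sigma^2h^2.$$
This gives the first inequality in (5.1).

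For the second, put $B=Z_0-2N$, so that $B(f^2)=2f(Z_0f-Nf)$. By Cauchy–Schwarz,
$$\iint|P(f^2)|\,g\le C\sigma h^2\qquad\text{for }P\in\{\partial_1,\dots,\partial_{n-1},A,B\}.\tag{5.2}$$
Since $[A,B]=2\partial_\tau+\alpha\partial_n$, we have
$$\alpha(\Delta-\partial_\tau)=\alpha\sum_{j<n}\partial_j\partial_j+\partial_n\big(2A-[A,B]\big)-\alpha\big([A,B]-A\big).$$
After expanding the commutators, each term on the right has the form $P'P$. Here $P$ is as in (5.2), and $P'$ has order at most two and polynomial coefficients of bounded degree and size.

Apply the identity to $f^2$, test with $\Psi$, and move each $P'$ onto $\Psi$. By (5.2) the right side is at most $C\sigma h^2$ in absolute value. By (2.1) the left side is $2\alpha\mathcal E(X,r)+O(\omega(4r))$. ∎

## 6. Decay of the frequency and the size of $\Sigma$

Let $K$ and $\Lambda$ be as in Lemma 6.

**Lemma 9.** *For every $\rho\in(0,\frac14]$ there is $\eta\in(0,\frac12)$ such that the following holds for all small $r$ and all $a\in(0,\Lambda]$. If $E\subset K$ lies in a ball $Q_r$ and*
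$$(1-\eta)a\le\Phi(Y,r)\le\Phi(Y,4r)\le a\qquad\text{for all }Y\in E,$$
*then $E$ is $\rho$-thin.*

*Proof.* Constants in this proof do not depend on $\eta$, $a$ or $r$. Suppose $E$ is not thin. By (4.1), for $Y\in E$,
$$3r+2\int_{\log r}^{\log4r}\frac{\|\dot v-Fv\|^2}H\,ds\le\eta a.$$
In particular $r\le\eta a$. Hence $|F-a|\le C\eta a$ at all radii in $[r,4r]$.

Let $h^2$ be the supremum of $H$ over $E\times[r,4r]$. By (4.3) and Lemma 7(ii), $H\ge ch^2$ on this set. So Lemma 8 applies with $\sigma^2=C\eta a$. Let $X$ and $\alpha$ be given by that lemma.

Since $W,M\ge0$, (3.1) gives $\|\nabla v\|^2\ge H-O(\omega)$, and therefore $\mathcal E(X,r)\ge ch^2$. By (5.1),
$$\alpha^2\mathcal E=\frac{(|\alpha|\mathcal E)^2}{\mathcal E}\le C(\sigma+r)^2h^2,\qquad\text{so}\qquad\mathcal D(X,r)\le C\eta a\,h^2.$$
Lemma 5 gives $W(X,r)\le C\eta a\,h^2$, and thus $\Phi(X,r)\le C\eta a$. For small $\eta$ this contradicts $\Phi(X,r)\ge(1-\eta)a$. ∎

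**Proposition 10.** *(i) For all $X\in K$ outside a set of parabolic dimension at most $n$, the function $v_X(\cdot,s)$ converges in $L^2(\gamma)$ to a nonzero limit as $s\to-\infty$.*

*(ii) For small $r$, the set $K$ can be covered by $Cr^{-n-1}$ balls of radius $r$. In particular $\mathcal P^{n+1}(K)<\infty$.*

*Proof.* Fix $\delta\in(0,1)$. Choose $\rho\le\frac14$ with $4C_0\le\rho^{-\delta/2}$, and take $\eta$ from Lemma 9. Let $r_j=\rho^jr_0$ with $r_0$ small. For $X\in K$ define integers $k_j(X)\ge0$ by
$$\Lambda(1-\eta)^{k_j+1}<\Phi(X,4r_j)\le\Lambda(1-\eta)^{k_j}.$$
They are nondecreasing in $j$. Put $\mathcal B_0=K$, and $\mathcal B_J=\{X\in K:k_J(X)\le\delta J/4\}$ for $J\ge1$. We claim that
$$\mathcal B_J\text{ can be covered by }Cr_J^{-n-\delta}\text{ balls of radius }r_J.\tag{6.1}$$

Consider the set $E$ of points with a prescribed sequence $(k_0,\dots,k_J)$. We refine a cover of $E$ from radius $r_j$ to radius $r_{j+1}$.

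- If $k_{j+1}=k_j$, then, because $4r_{j+1}\le r_j$, Lemma 9 applies in each ball with $a=\Lambda(1-\eta)^{k_j}$. The number of balls is multiplied by at most $C_0\rho^{-n}$.
- Otherwise it is multiplied by at most $C_0\rho^{-n-2}$. This happens at most $k_J$ times.

The sequences occurring in $\mathcal B_J$ are nondecreasing with values in $\{0,\dots,J\}$. There are at most $\binom{2J+1}{J}\le2\cdot4^J$ of them. So $C(4C_0)^J\rho^{-nJ-\delta J/2}$ balls suffice, which proves (6.1).

Next put
$$I_j(X)=\int_{\log r_{j+1}}^{\log r_j}\frac{\|\dot v\|}{\|v\|}\,ds.$$
We have $\|\dot v\|\le F\|v\|+\|\dot v-Fv\|$. So (4.1) and $\Phi\le\Lambda$ give $I_j\le C\Phi(X,r_j)^{1/2}$. With $q=(1-\eta)^{\delta/8}<1$, this yields
$$I_j\le C\ \text{ on }K,\qquad I_j\le Cq^j\ \text{ on }K\setminus\mathcal B_j.\tag{6.2}$$
Note that $I_j$ bounds the variation of $\log\|v\|$ between the radii $r_{j+1}$ and $r_j$.

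(i) If $X$ lies in only finitely many $\mathcal B_j$, then $\sum_jI_j(X)<\infty$. So $\|v\|$ has a finite positive limit and $\int_{-\infty}\|\dot v\|\,ds<\infty$. Thus $v$ converges to a nonzero limit. By (6.1), the remaining points form a set of dimension at most $n+\delta$. Since $\delta$ is arbitrary, (i) follows.

(ii) Take $\delta=\frac12$, and let $\mathcal N\subset K$ be $2r_J$-separated. For $X\in\mathcal N$, let $i(X)$ be the largest $i\le J$ with $X\in\mathcal B_i$. By (6.2),
$$H(X,r_J)\ge cH(X,r_{i(X)}),$$
with $c$ independent of $X$ and $J$.

Fix $i$ and one ball of the cover (6.1) of $\mathcal B_i$. Consider the points $X\in\mathcal N$ in this ball with $i(X)=i$, and let $X'$ be one of them. The balls $Q_{r_J}(X)$ are disjoint and lie in $Q_{3r_i}(X')$. By Lemma 7 and (4.3),
$$\mu(Q_{r_J}(X))\ge cr_J^{n+1}H(X',r_i)^{1/2},\qquad\mu(Q_{3r_i}(X'))\le Cr_i^{n+1}H(X',r_i)^{1/2}.$$
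So there are at most $C(r_i/r_J)^{n+1}$ such points. Summing over balls and over $i$,
$$\#\mathcal N\le C\sum_{i=0}^Jr_i^{-n-1/2}(r_i/r_J)^{n+1}\le Cr_J^{-n-1}.$$
Taking $\mathcal N$ maximal proves (ii). ∎

## 7. Proof of Theorem 1

All assertions are local, so we work in $U$.

### Part (a)

Almost every point of $\{u=0,\chi=1\}$ is a Lebesgue point of $m$, with respect to the balls $Q_r$, with value $0$. By (3.4) such a point lies in $\Sigma$. By Proposition 10(ii), $\Sigma$ is Lebesgue null.

### Part (c)

*Step 1. The set $S'=\{X\in\Gamma\cap U:\liminf_{r\to0}\mathcal D(X,r)>0\}$ has dimension at most $n$.*

Choose $h\ge1$ with $H\le h^2$ at all zeros of $u$ in $U$. Fix $\rho$ and $\kappa>0$, and then a small $\sigma>0$. The part of $S'$ where $\liminf\mathcal D>\kappa$ is a countable union of sets $E_l$ on which
$$\mathcal D(X,r)>\kappa\quad\text{and}\quad\int_{-\infty}^{\log4r}\|\dot v_X\|^2ds\le\sigma^2\qquad\text{for all }r\le1/l.$$
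Suppose the intersection of $E_l$ with a ball $Q_r$ is not $\rho$-thin. Lemma 8 with $a=0$ then gives a point of $E_l$ with $\mathcal D(X,r)\le C(\sigma+\omega(4r))$. This is impossible for small $\sigma$ and $r$.

So $E_l$ is thin in every small ball. Iteration gives $\dim_{\mathcal P}E_l\le n+\log C_0/\log(1/\rho)$. Take the union over $l$ and over a sequence $\kappa\to0$, and then let $\rho\to0$.

*Step 2. Blow-ups outside $S'$.*

Let $X\in\Gamma\setminus S'$ and choose $r_k\to0$ with $\mathcal D(X,r_k)\to0$. By Lemma 3, a subsequence of the rescalings converges to a variational solution $(u_0,\chi_0)$. On an open time interval, $u_0$ depends only on one spatial coordinate $z=y\cdot\nu$. By homogeneity,
$$u_0=a_+z_++a_-(-z)_+\qquad\text{for }\tau\le0,$$
with $a_\pm\ge0$.

For a.e. $\tau<0$, (V1) says that $(\partial_zu_0)^2+1-\chi_0$ is constant in $y$. Also $\int(1-\chi_0)G_0\,dy=-\Theta(X)$ by (3.4). Recall that $\chi_0\in\{0,1\}$, with $\chi_0=1$ where $u_0>0$. Up to the sign of $\nu$, this leaves three cases:

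1. $u_0=z_+$ and $\Theta(X)=-\frac12$. Then $X\in R$.
2. $u_0=\theta|z|$ with $\theta\ge0$, and $\Theta(X)=0$. Then $X\in\Sigma$.
3. $u_0=0$ and $\Theta(X)=-1$.

*Step 3. Case 3 does not occur.*

Choose $\delta_0>0$ such that $\gamma(E)\le3\delta_0$ implies $\int_E(1+|y|^2)\,d\gamma\le\frac12$. Suppose $\gamma(\{v>0\})\le3\delta_0$. By Cauchy–Schwarz, the orthogonal projection $\Pi v$ onto affine functions satisfies $\|\Pi v\|^2\le\frac12\|v\|^2$. The Hermite expansion then gives
$$\|\nabla v\|^2\ge2\|v-\Pi v\|^2\ge\|v\|^2.\tag{7.1}$$

In case 3, $H(X,r_k)\to0$ and $\overline W(X,r_k)\to-1$. Fix a small $r=r_k$. By continuity of $H$ and $\overline W$, every $Y$ in a space-time neighbourhood of $X$ satisfies
$$H(Y,r)<\delta_0/2,\qquad W(Y,r)<-1+\delta_0.$$

Decrease the radius. As long as $H(Y,\cdot)\le\delta_0$, (3.1) and the monotonicity of $W$ give $M\ge1-3\delta_0$. Hence $\gamma(\{v>0\})\le3\delta_0$, and (7.1) and (3.2) give $\dot H\ge-C\omega$. By continuity,
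$$H(Y,r')\le\delta_0/2+C\omega(r)<\delta_0\qquad\text{for all }r'<r.$$
This forces $u(Y)=0$. So $u$ vanishes near $X$, contradicting $X\in\Gamma$.

*Step 4.* We have shown that $\Gamma\cap U\subset S'\cup R\cup\Sigma$. Suppose $X$ is in case 2 and lies outside the exceptional sets of Proposition 10(i). Then its blow-up is unique and nonzero, so $X\in\Sigma_*$. Countably many sets $K$ cover $\Sigma\cap U$, and (c) follows.

### Part (b)

At every point of $R$ we have $\limsup_{r\to0}r^{-n-1}\mu(Q_r(X))\ge c(n)>0$. By Vitali's covering lemma, $R$ has locally finite $\mathcal P^{n+1}$ measure. The same holds for the closed set $\Sigma$ by Proposition 10(ii). Finally, $\mathcal P^{n+1}(S')=0$.

### Part (d)

Slicing a cover by balls gives $\int^*\mathcal H^k(E^t)\,dt\le C\mathcal P^{k+2}(E)$ for $k\ge0$. So for a.e. $t$, the set $\Gamma^t$ has locally finite $\mathcal H^{n-1}$ measure and $\dim_{\mathcal H}S^t\le n-2$. For a.e. $t$ we also have:

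- $f=u_t(\cdot,t)\in L^2_{\rm loc}$;
- $\mu^t=\Delta u(\cdot,t)-f$ is a nonnegative measure supported in $\Gamma^t$;
- (a), (V1) and $\frac12\Delta u^2=|\nabla u|^2+uf$ hold on the slice;
- $O=\{u(\cdot,t)>0\}$ has locally finite perimeter, by (2.1) and (a).

Fix such a time $t$.

First, $\mu^t\ll\mathcal H^{n-1}$. Indeed, a compact $\mathcal H^{n-1}$-null set admits Lipschitz cutoffs $0\le\varphi\le1$, equal to $1$ on it, with $\int|\nabla\varphi|$ and $|\operatorname{spt}\varphi|$ arbitrarily small. For these,
$$\int\varphi\,d\mu^t\le L\int|\nabla\varphi|+\int_{\operatorname{spt}\varphi}|f|\to0.$$

Since $f\in L^1_{\rm loc}$, we have $r^{1-n}\int_{B_r(x)}|f|\to0$ for $\mathcal H^{n-1}$-a.e. $x$. Consider only such points, and rescale within the slice. All terms containing $f$ then vanish in the limit.

Let $x\in R^t$. Along a sequence of radii the rescalings converge to $z_+$. So the rescaled measures $\mu^t$ converge to $\mathcal H^{n-1}\llcorner\{z=0\}$. The identity for $\Delta u^2$ shows that the gradients converge strongly in $L^2_{\rm loc}$. By (V1), any weak-* limit of the rescaled $\chi$ differs from $1_{\{z>0\}}$ by a constant. This constant is zero because $0\le\chi\le1$. So $x$ lies in the measure-theoretic boundary of $O$.

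Let $x\in\Sigma_*^t$. Then $O$ has density one at $x$, and the rescaled measures $\mu^t$ converge to $2\theta\,\mathcal H^{n-1}\llcorner\{z=0\}$. Moreover, the zeros $x'$ of $u(\cdot,t)$ satisfy $|(x'-x)\cdot\nu|=o(|x'-x|)$ as $x'\to x$. By the standard cone criterion, $\Sigma_*^t$ is countably rectifiable.

By the theorems of De Giorgi and Federer, $\partial^*O$ is rectifiable and equals the measure-theoretic boundary of $O$ up to an $\mathcal H^{n-1}$-null set. We have $\partial^*O\subset\Gamma^t\setminus\Sigma_*^t$ and $\mathcal H^{n-1}(S^t)=0$. Hence $R^t=\partial^*O$ up to a null set, and $\Gamma^t$ is rectifiable.

The density of $\mu^t$ with respect to $\mathcal H^{n-1}\llcorner\Gamma^t$ therefore equals, almost everywhere, the limit of $\mu^t(B_r(x))$ divided by the volume of an $(n-1)$-ball of radius $r$. Along the sequences above, this limit is $1$ on $R^t$ and $2\theta$ on $\Sigma_*^t$. This is (1.2). ∎
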